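\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Characterization of Signals with Sparse\\ Non-Harmonic Fourier Approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which square integrable signals on an interval can be approximated at the rate $K^{-\alpha}$ by non-harmonic Fourier sums with $K$ freely chosen frequencies. Neither a separation of the frequencies nor a bound on the amplitudes is assumed. For real frequencies and $\alpha<1$, and for complex frequencies and all $\alpha>0$, we give necessary and sufficient conditions on the Fourier coefficients of the signal after multiplication by fixed dyadic windows. For real frequencies and all $\alpha>1/2$, we describe the approximation space by Fourier series with time-dependent coefficients. These results are the counterpart for exponential sums of the theorems of Peller, Pekarskii and Petrushev on rational functions and free-knot splines. The main tool is a stable decomposition: every sum with $K$ real frequencies is a sum of harmonic carriers with nearly polynomial amplitudes, whose degrees add up to $O(K)$ and whose total energy is bounded by a constant times the energy of the sum.

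\noindent\textbf{Keywords:} non-harmonic Fourier sums, sparse exponential sums, nonlinear approximation, approximation spaces, Bernstein inequality, Fourier coefficients.

\noindent\textbf{AMS classification:} 41A17, 41A25, 41A27, 41A30, 42C15.
\end{abstract}

\section{Introduction}

Let $f\in L^2(0,1)$ have the Fourier coefficients $c_n(f)=\int_0^1f(t)\e^{-2\pi\ii nt}\dd t$. Any other interval $(0,P)$ reduces to this one by scaling. The best approximation by $K$ terms of the Fourier series keeps the $K$ largest coefficients. By a theorem of Stechkin, see \cite{St,DeV}, its error $e_K$ satisfies
\begin{equation}\label{stechkin}
\sum_{K\ge1}\frac1K\,(K^{\alpha}e_{K-1})^{\tau}<\infty
\iff \sum_{n\in\Z}|c_n(f)|^\tau<\infty,
\qquad \frac1\tau=\alpha+\frac12 .
\end{equation}
In particular, a smooth signal with $f(0)\ne f(1)$ is only approximated at the rate $K^{-1/2}$.

One expects more from sums
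\begin{equation}\label{model}
g(t)=\sum_{\nu=1}^K\gamma_\nu\,\e^{2\pi\ii a_\nu t},\qquad \gamma_\nu\in\C,
\end{equation}
whose real or complex frequencies $a_\nu$ are adapted to the signal. Consider for example $f(t)=\e^{\ii/t}$. Harmonic frequencies give the approximation order $1/4$. We will see that the order is exactly $1/3$ for real frequencies and exactly $1/2$ for complex frequencies.

Petz, Plonka and Derevianko \cite{PPD} reconstruct non-harmonic sums from their Fourier coefficients. They leave open the question of optimal approximation by such sums and of the rates for classes of signals. The obstacle to a theory like \eqref{stechkin} is cancellation. Frequencies may collide, and the amplitudes $\gamma_\nu$ may be arbitrarily large compared with $g$. Hence the representation \eqref{model} says almost nothing about the size of $g$ or of its Fourier coefficients.

\medskip
\textbf{Contents of this paper.}
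We find the analogues of \eqref{stechkin} for real and for complex frequencies in the $L^2$ norm. They are stated in Section~\ref{sec:main}. Roughly, an oscillation located at distance about $2^{-j}$ from an endpoint of the interval costs $2^j$ harmonic frequencies, $2^{j/2}$ real frequencies, or a bounded number of complex frequencies. The theorems make this precise and show that no choice of frequencies gives a better rate.

As in \cite{PPD}, the starting point is that the Fourier coefficients of \eqref{model} are values of a rational function. In Section~\ref{sec:rat} we split this function into two parts, one for each endpoint. We bound both parts by the norm of $g$, after multiplication by a bounded analytic function. In Section~\ref{sec:cover} we show that the region where this multiplier is small has size $O(K)$. Section~\ref{sec:dec} contains the resulting stable decomposition of exponential sums, from which we derive the characterizations in Section~\ref{sec:proofs}. Finally, Section~\ref{sec:ex} gives sharp rates for Besov classes, chirps and endpoint singularities.

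\medskip
\textbf{Related literature.}
Rational functions, free-knot splines and exponential sums are the classical nonlinear families of approximation theory, see \cite{Br}. For the first two, the approximation spaces were identified by Peller, Pekarskii and Petrushev \cite{Pel,Pek,Pet}. Through the Laplace transform, Pekarskii's theorem also covers decaying exponentials on a half-line. It does not apply to a finite interval, where undamped and growing terms are admissible. There, rates have mainly been studied for special functions, see e.g.\ \cite{BM,BH,PRC}. Best $K$-term harmonic approximation of Besov classes is treated in \cite{DT95}. We are not aware of an earlier characterization for real or complex frequencies on an interval.

The idea of replacing a cluster of frequencies by a carrier times a polynomial is taken from sparse Fourier algorithms \cite{CKPS,Zh}. It is also used for positive semidefinite Toeplitz matrices in \cite{KLM}. The degrees in those papers lose polynomial or logarithmic factors. To identify approximation spaces we need a total degree linear in $K$, together with control of the energies of the pieces. Sharp pointwise inequalities for exponential sums can be found in \cite{Er}.

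Several of our tools have known sources. The windows form a frame in the sense of \cite{DGM}, and a similar endpoint decomposition describes Schatten class Hankel operators on an interval \cite{Ro}. The multiplier in Section~\ref{sec:rat} comes from a penalized version of the constrained equilibrium problem of \cite{Ra}, and it is used in the spirit of Beurling--Malliavin theory \cite{MP}. The $\bar\partial$ representation and the counting of boxes follow Dyn'kin \cite{Dy}. The integration by parts in Section~\ref{sec:dec} is the one in Wolff's proof of the corona theorem, see \cite{Ga}. The thinning of discs adapts quasi-uniform sampling \cite{Va}, and Lemma~\ref{lem:sum} uses Maurey's argument, compare \cite{Pi,DT96}.

\section{Approximation Spaces of Non-Harmonic Sums}\label{sec:main}

We write $\|\cdot\|$ for the norm of $L^2(0,1)$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on fixed exponents and windows, but never on $K$, the frequencies or the signal. Throughout,
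\[
\alpha>0,\qquad \frac1\tau=\alpha+\frac12 .
\]

\subsection{Errors of Best Approximation}

Let $\PP_m$ be the space of polynomials of degree less than $m$, with $\PP_0=\{0\}$, and put $\delta_m(u):=\dist(u,\PP_m)$. For $X\in\{\Z,\R,\C\}$ let $\Sigma_K^X$ be the set of all sums
\[
\sum_\nu p_\nu(t)\,\e^{2\pi\ii a_\nu t},\qquad a_\nu\in X,\quad p_\nu\in\PP_{m_\nu},\quad \sum_\nu m_\nu\le K,
\]
and let $E_K^X(f):=\dist(f,\Sigma_K^X)$. The function $t^l\e^{2\pi\ii at}$ is a limit of divided differences of $l+1$ exponentials. Therefore $E_K^\R$ and $E_K^\C$ are exactly the errors of best approximation by the sums \eqref{model}. For real $f$, the error of the cosine model $\sum_{\nu\le K}\gamma_\nu\cos(2\pi a_\nu t+b_\nu)$ of \cite{PPD} lies between $E^\R_{2K}(f)$ and $E^\R_K(f)$. So it has the same approximation spaces as $E^\R$.

For a nonincreasing sequence $e=(e_K)_{K\ge0}$ and $0<q\le\infty$ we put
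\[
\|e\|_{\alpha,q}:=\Big(\sum_{K\ge1}\frac1K\,(K^\alpha e_{K-1})^q\Big)^{1/q},
\]
with the supremum for $q=\infty$. For two such error sequences of a signal we write $e\prec_\beta e'$ if
\[
e_K\lesssim K^{-\beta}\sum_{k=1}^Kk^{\beta-1}e'_{k-1}\qquad\text{for all }K\ge1 .
\]
All our error sequences start with $e_0=\|f\|$. By Hardy's inequality, $e\prec_\beta e'$ then implies $\|e\|_{\alpha,q}\lesssim\|e'\|_{\alpha,q}$ for all $\alpha<\beta$ and all $q$.

\subsection{Local Fourier Coefficients}

Fix a smooth $\varphi\ge0$ supported in $[\frac14,\frac34]$ with $\sum_{j\in\Z}\varphi(2^jt)^2=1$ for $t>0$. For $j\ge1$ let $\varphi_j(t):=\varphi(2^jt)$ and $\varphi_{-j}(t):=\varphi_j(1-t)$. Let $\varphi_0(t):=\varphi(\min\{t,1-t\})$. This function is smooth, since $\varphi=1$ on $[\frac38,\frac12]$, and $\sum_{j\in\Z}\varphi_j^2=1$ on $(0,1)$. For $j,k\in\Z$ we define
\[
\psi_{j,k}(t):=2^{|j|/2}\varphi_j(t)\,\e^{2\pi\ii2^{|j|}kt},\qquad
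f_{j,k}:=\langle f,\psi_{j,k}\rangle=2^{|j|/2}\,c_{2^{|j|}k}(\varphi_jf).
\]
The window $\varphi_j$ is supported in an interval of length $2^{-|j|}$, so $\sum_k|f_{j,k}|^2=\|\varphi_jf\|^2$. Thus the map $f\mapsto(f_{j,k})$ is an isometry into $\ell^2$, and $f=\sum f_{j,k}\psi_{j,k}$.

For $n\in\Z$ and $m\in\N$, the \emph{block} of size $m$ is
\[
\Gamma(n,m):=\big\{(j,k):\ 2^{|j|}+|2^{|j|}k-n|\le m\,2^{|j|/2}\big\}.
\]
It describes the part of the time-frequency plane occupied by $\e^{2\pi\ii nt}\PP_m$, and it contains at most $3m2^{-|j|/2}$ indices of level $j$. We use two ways of discarding coefficients.
\begin{itemize}
\item $\sigma_K(f)$ is the infimum of the $\ell^2$ norm of the $f_{j,k}$ outside a set of $K$ indices.
\item $\sigma_K^\Gamma(f)$ is the infimum of the $\ell^2$ norm of the $f_{j,k}$ outside a union of blocks whose sizes add up to at most $K$.
\end{itemize}
Finally, we introduce the quasi-norms
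\[
|f|_{\alpha,u}:=\Big(\sum_{j\in\Z}2^{|j|\alpha u/2}\Big(\sum_{k\in\Z}|f_{j,k}|^\tau\Big)^{u/\tau}\Big)^{1/u}.
\]

\subsection{The Characterizations}

\begin{theorem}[Real frequencies, coefficient condition]\label{thm:real}
For every $f\in L^2(0,1)$ we have $E^\R(f)\prec_\beta\sigma^\Gamma(f)$ for all $\beta>0$, and $\sigma^\Gamma(f)\prec_\beta E^\R(f)$ for $0<\beta<1$. Hence, for $0<\alpha<1$ and $0<q\le\infty$,
\[
\|E^\R(f)\|_{\alpha,q}\asymp\|\sigma^\Gamma(f)\|_{\alpha,q}.
\]
Moreover, for $0<\alpha<1$,
\begin{equation}\label{sandwich}
|f|_{\alpha,2}\lesssim\|E^\R(f)\|_{\alpha,\tau}\lesssim|f|_{\alpha,\tau}.
\end{equation}
\end{theorem}

\begin{theorem}[Real frequencies, expansions]\label{thm:exp}
For every $f\in L^2(0,1)$ and all $\beta>0$ we have $E^\Z(f)\prec_\beta E^\R(f)$. For all $\alpha>1/2$,
\[
\|E^\R(f)\|_{\alpha,\tau}^\tau\asymp\inf\Big\{\sum_{n\in\Z}\|\delta(u_n)\|_{\alpha,\tau}^\tau:\ f(t)=\sum_{n\in\Z}u_n(t)\,\e^{2\pi\ii nt}\Big\}.
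\]
\end{theorem}

Together the two theorems cover all $\alpha>0$. Restricting the $u_n$ to constants gives back the condition in \eqref{stechkin}. Thus, as far as rates are concerned, free real frequencies are worth exactly as much as polynomial amplitudes on the harmonic grid.

\begin{theorem}[Complex frequencies]\label{thm:complex}
For every $f\in L^2(0,1)$ and all $\beta>0$ we have $E^\C(f)\prec_\beta\sigma(f)$ and $\sigma(f)\prec_\beta E^\C(f)$. Hence $\|E^\C(f)\|_{\alpha,q}\asymp\|\sigma(f)\|_{\alpha,q}$ for all $\alpha>0$ and $0<q\le\infty$. In particular,
\[
\|E^\C(f)\|_{\alpha,\tau}^\tau\asymp\sum_{j,k\in\Z}|f_{j,k}|^\tau .
\]
\end{theorem}

\begin{remark}
1. The range of $\alpha$ in Theorem~\ref{thm:real} cannot be enlarged. For $f=1$ we have $E_1^\R(f)=0$. But $\sigma^\Gamma_K(f)\gtrsim1/K$, because blocks of size at most $K$ contain no level with $2^{|j|/2}>K$.

2. For real frequencies and $\alpha\ge1$, our characterization asks for the existence of an expansion. We do not have a test by explicit coefficients in this range. We also do not characterize approximation in $L^p$ for $p\ne2$.
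\end{remark}

\section{Bounds for the Rational Parts of the Fourier Transform}\label{sec:rat}

Let $0\ne g\in\Sigma_K^\C$. Integrating term by term, we obtain
\begin{equation}\label{G}
G(z):=\int_0^1g(t)\,\e^{-\ii zt}\dd t=R(z)-\e^{-\ii z}R_1(z),\qquad R=\frac pd,\quad R_1=\frac{p_1}d .
\end{equation}
Here $d$ is the monic polynomial whose zeros are the numbers $2\pi a_\nu$ and $2\pi\bar a_\nu$, each counted $m_\nu$ times. It has real coefficients and degree $N\le2K$, and the polynomials $p,p_1$ have smaller degree. Apart from the poles, $c_n(g)=(R-R_1)(2\pi n)$. This is the rational structure used in \cite{PPD}. The two terms in \eqref{G} may be huge and cancel each other. We show that this only happens in a small region.

Choose $\eta\in[1,2]$ such that $d$ has no zero on the line $\operatorname{Im}z=-\eta$. We use the two coordinates
\[
z=x+\ii y,\qquad Z=z+\ii\eta=x+\ii Y,
\]
and put $\Pi:=\{Y>0\}$. In the coordinate $Z$ the zeros of $d$ are $s_j+\ii b_j$, $j=1,\dots,N$, with $b_j\ne0$. Let $d_\pm$ be the monic polynomials with the zeros $s_j\pm\ii|b_j|$. Then $B:=d/d_-$ is a Blaschke product in $\Pi$ of degree at most $N$. Put
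\[
\mu(x):=\sum_{j=1}^N\frac{|b_j|}{(x-s_j)^2+b_j^2},\qquad \int_\R\mu=\pi N .
\]
Let $\Lambda$ be the Fourier multiplier with symbol $|\xi|$ on $\R$, so that $P_Y=\e^{-Y\Lambda}$ is the Poisson integral.

\begin{lemma}\label{lem:w}
There is a function $w\ge0$ in $L^1(\R)\cap W^{1,2}(\R)$ with
\begin{equation}\label{weq}
\Lambda w+\tfrac14\min\{w,1\}=\mu .
\end{equation}
It satisfies $\int_\R\min\{w,1\}=4\pi N$, and for every component $I$ of $\{w>1\}$,
\begin{equation}\label{wI}
\int_Iw\le2\pi|I|\,\big(1+\tfrac14|I|\big).
\end{equation}
\end{lemma}

\begin{proof}
1. The operator $(\Lambda+\frac14)^{-1}=\int_0^\infty\e^{-Y/4}P_Y\dd Y$ is a convolution with a positive kernel of integral $4$, and it maps $L^2$ into $W^{1,2}$. Equation \eqref{weq} says that $w$ is a fixed point of the monotone map
\[
\Psi(w):=(\Lambda+\tfrac14)^{-1}\big(\mu+\tfrac14(w-1)_+\big).
\]
For large $H$ put
\[
\overline w(x):=\frac12\sum_j\log\frac{(x-s_j)^2+H^2}{(x-s_j)^2+b_j^2},\qquad
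\mu_H(x):=\sum_j\frac H{(x-s_j)^2+H^2}.
\]
Then $\Lambda\overline w=\mu-\mu_H$ and $\mu_H\le N/H$. The $j$-th logarithm is at least $(H^2-b_j^2)/((x-s_j)^2+H^2)$. Hence $\mu_H\le\frac14\min\{\overline w,1\}$ for large $H$, which gives $\Psi(\overline w)\le\overline w$. The iterates $\Psi^n(0)$ therefore increase to a fixed point $w\le\overline w$. Since $\overline w\in L^1\cap L^2$, we have $w\in L^1\cap W^{1,2}$. Integrating $w=\Psi(w)$ yields $\int\min\{w,1\}=4\int\mu$.

2. The function $w$ is continuous and vanishes at infinity. By \eqref{weq} we have $\partial_YP_Yw=-P_Y\Lambda w\le\frac14$, so $P_Yw\le w+Y/4$. We evaluate this at an endpoint of $I$, where $w=1$, with $Y=|I|$. There the Poisson kernel is at least $1/(2\pi|I|)$ on $I$, and \eqref{wI} follows.
\end{proof}

Let $O$ be the outer function in $\Pi$ with boundary values $\exp(-w-\ii\tilde w)$, where $\tilde w$ is the conjugate function. Then $\tilde w'=\Lambda w$. We define the multiplier
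\begin{equation}\label{Theta}
\Theta:=OB,\qquad |\Theta|=\e^{-P_Yw}\,|B|\le1\quad\text{in }\Pi .
\end{equation}
It depends only on $d$ and $\eta$.

\begin{theorem}\label{thm:R}
The function $F:=\Theta R$ belongs to the Hardy space $H^2(\Pi)$, and $\|F\|_{H^2(\Pi)}\lesssim\|g\|$.
\end{theorem}

\begin{proof}
1. The functions $F=Op/d_-$ and $F_1:=\Theta R_1=Op_1/d_-$ lie in $H^2(\Pi)$, and their boundary values lie in $W^{1,2}$. On the line $Y=0$ we write
\[
F(x)=\int_0^\infty v(t)\e^{\ii xt}\dd t,\qquad F_1(x)=\int_0^\infty v_1(t)\e^{\ii xt}\dd t .
\]
On this line consider the unimodular function $U=\e^{\ii\phi}:=(\overline O/O)(d_-/d_+)$. By \eqref{weq},
\[
\phi'=2\Lambda w-2\mu=-\tfrac12\min\{w,1\}\ge-\tfrac12 .
\]
The product $UF_1=\overline O\,p_1/d_+$ belongs to the Hardy space of the lower half-plane. So its spectrum lies in $t\le0$, and Plancherel's theorem gives
\[
0\ge\int_\R-\ii\,(UF_1)'\,\overline{UF_1}\dd x=\int_\R\phi'|F_1|^2\dd x+2\pi\int_0^\infty t\,|v_1(t)|^2\dd t .
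\]
Hence $\int_0^\infty t|v_1|^2\le\frac12\int_0^\infty|v_1|^2$. In particular,
\begin{equation}\label{half}
\int_0^\infty|v_1|^2\le2\int_0^1|v_1|^2 .
\end{equation}

2. On the line $Y=0$ we have $\Theta G=F-\e^{-\eta}\e^{-\ii x}F_1$. Since $|\Theta|\le1$, the $L^2$ norm of this function is at most $\sqrt{2\pi}\,\|g\|$. Thus
\[
\int_\R|v(t)-\e^{-\eta}v_1(t+1)|^2\dd t\le\|g\|^2,
\]
where $v$ and $v_1$ are extended by zero. The part $t<0$ of the integral shows that $\int_0^1|v_1|^2\le\e^4\|g\|^2$. Now \eqref{half} bounds the norm of $v_1$, and the triangle inequality bounds the norm of $v$.
\end{proof}

\section{The Region Where the Multiplier Is Small}\label{sec:cover}

By Theorem~\ref{thm:R}, the function $R$ is under control outside the set
\[
\UU:=\{z:\ y\ge0,\ |\Theta(z)|\le\e^{-1}\}.
\]
Note that $Y\ge1$ on $\UU$. The set $\UU$ is compact, since $w\in L^1$ and $B(\infty)=1$. For $s\in\R$ and $m\ge1$ we call
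\[
D(s,m):=\{z:\ |Z-s|\le m\sqrt Y\}
\]
a disc of size $m$. It is tangent to the boundary of $\Pi$ at $s$. We put $\kappa_s(z):=Y/|Z-s|^2$, so that $D(s,m)=\{m^2\kappa_s\ge1\}$ in $\Pi$.

\begin{lemma}\label{lem:discs}
For finitely many $s_\nu\in\R$ and $m_\nu\ge1$, the set $\{z:\ y\ge0,\ \sum_\nu m_\nu^2\kappa_{s_\nu}(z)\ge1\}$ is covered by discs $D(2\pi n,m)$ with $n\in\Z$ and $m\in\N$, whose sizes add up to at most $C\sum_\nu m_\nu$.
\end{lemma}

\begin{proof}
1. Consider any finite family of discs $D(s_\nu,m_\nu)$ of total size $T$, and let $k\ge1$. We claim that the points lying in at least $k$ of these discs can be covered by discs of total size $\lesssim T\log(2k)/k$.

Number the discs so that $m_1\ge m_2\ge\dots$. For $\nu\ge k$ let $J_\nu$ consist of $k$ indices $l\le\nu$ with the smallest values of $|s_l-s_\nu|/m_l$. Mark each index independently with probability $\theta=\log(2k)/k$. Keep the marked discs, and also keep each disc $\nu\ge k$ for which $J_\nu$ contains no marked index. The expected total size of the kept discs is at most $(\theta+\e^{-\theta k})T\lesssim T\log(2k)/k$. Fix an outcome satisfying this bound.

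Let $z$ lie in at least $k$ discs, and let $\nu$ be the largest index among them. Each of these discs $l$ satisfies
\[
|s_l-s_\nu|\le(m_l+m_\nu)\sqrt Y\le2m_l\sqrt Y .
\]
By the choice of $J_\nu$, the bound $|s_l-s_\nu|\le2m_l\sqrt Y$ then holds for all $l\in J_\nu$. So $z\in D(s_l,3m_l)$ for all $l\in J_\nu$. Either some $l\in J_\nu$ is marked, or the disc $\nu$ is kept. Tripling the sizes of the kept discs proves the claim.

2. Let $\sum_\nu m_\nu^2\kappa_{s_\nu}(z)\ge1$. Then for some $k\in\{1,2,4,\dots\}$ at least $k$ summands are $\ge\frac14k^{-3/2}$. Otherwise the sum would be at most $\frac14\sum_{l\ge0}2^{-l/2}<1$. Thus $z$ lies in at least $k$ of the discs $D(s_\nu,2k^{3/4}m_\nu)$. We apply the claim to this family for each dyadic $k$. The sum of $k^{3/4}\log(2k)/k$ over these $k$ converges.

Finally, since $Y\ge1$, we may move each point of tangency to $2\pi\Z$ and replace the size $m$ by $\lceil m+\pi\rceil$.
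\end{proof}

We also tile the half-plane $y\ge0$ by \emph{boxes}. The boxes of level $0$ are $[k,k+1)\times[0,1)$, and those of level $l\ge1$ are $[2^lk,2^l(k+1))\times[2^{l-1},2^l)$, with $k\in\Z$. On a box of level $l$ we have $Y\asymp2^l$.

\begin{lemma}\label{lem:U}
(a) If $g\in\Sigma_K^\R$, then $\UU$ is covered by discs $D(2\pi n_\nu,m_\nu)$ with $n_\nu\in\Z$, $m_\nu\in\N$ and $\sum_\nu m_\nu\lesssim K$.

(b) If $g\in\Sigma_K^\C$, then $\UU$ meets at most $CK$ boxes.
\end{lemma}

\begin{proof}
By \eqref{Theta}, the set $\UU$ is contained in the union of $\UU_1=\{P_Yw\ge\frac12\}$ and $\UU_2=\{|B|\le\e^{-1/2}\}$, both taken within $y\ge0$.

1. We cover $\UU_1$ by discs. Write $w=w_0+\sum_Iw1_I$, where $I$ runs through the components of $\{w>1\}$ with $|I|>1$. By Lemma~\ref{lem:w} we have $\sum_I|I|\lesssim K$, $\int_Iw\lesssim|I|^2$ and $\int w_0\lesssim K$.

Choose $O(K)$ points $x_l$ that divide $\R$ into intervals on each of which $w_0$ has integral at most $\frac12$. The function $s\mapsto\kappa_s(z)$ is at most $1$ and is monotone on either side of $x$. Therefore
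\[
P_Yw_0(x)=\frac1\pi\int\kappa_s(z)w_0(s)\dd s\le\frac1{2\pi}\Big(1+\sum_l\kappa_{x_l}(z)\Big).
\]
Let $x_I$ be the midpoint of $I$. If $|Z-x_I|\ge|I|$, then $P_Y(w1_I)(x)\lesssim|I|^2\kappa_{x_I}(z)$. If $|Z-x_I|<|I|$, then $|I|^2\kappa_{x_I}(z)\ge1$. It follows that
\[
\sum_l\kappa_{x_l}(z)+\sum_I|I|^2\kappa_{x_I}(z)\gtrsim1\qquad\text{on }\UU_1 .
\]
By Lemma~\ref{lem:discs}, $\UU_1$ is covered by discs of total size $O(K)$.

2. For real frequencies all $b_j$ equal $\eta$, and
\[
-\log|B|=\frac12\sum_j\log\Big(1+\frac{4\eta Y}{|Z-s_j-\ii\eta|^2}\Big).
\]
If $|Z-s_j|\ge4$ for all $j$, this is at most $16\sum_j\kappa_{s_j}(z)$. Otherwise $\kappa_{s_j}(z)\ge\frac1{16}$ for some $j$. So $\sum_j\kappa_{s_j}\gtrsim1$ on $\UU_2$, and Lemma~\ref{lem:discs} gives (a).

3. A disc of size $m$ meets $O(m2^{-l/2})$ boxes of level $l$, and hence $O(m)$ boxes in all. Thus $\UU_1$ meets $O(K)$ boxes. For $\UU_2$ we use that $|B|=1$ on $Y=0$. Hardy's inequality on vertical lines and the area formula give
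\[
\iint_\Pi\frac{(1-|B|)^2}{Y^2}\dd A\le4\iint_\Pi|B'|^2\dd A\le4\pi N .
\]
If $|B(Z_0)|\le\e^{-1/2}$, then $|B'|\le1/(2Y)$ implies $|B|\le0.7$ for $|Z-Z_0|\le Y_0/10$. Each such set contributes a positive constant to the first integral. Choosing one point $Z_0$ in each box that meets $\UU_2$ gives sets of bounded overlap. This proves (b).
\end{proof}

\section{Stable Decomposition of Exponential Sums}\label{sec:dec}

The next theorem is the core of the paper.

\begin{theorem}\label{thm:dec}
(a) There are absolute constants $C,c>0$ such that every $g\in\Sigma_K^\R$ is a finite sum
\[
g(t)=\sum_\nu u_\nu(t)\,\e^{2\pi\ii n_\nu t},\qquad n_\nu\in\Z,
\]
where, for some $m_\nu\in\N$ and $\eps_\nu\ge0$,
\[
\sum_\nu m_\nu\le CK,\qquad\sum_\nu\eps_\nu^2\le C\|g\|^2,\qquad
\delta_M(u_\nu)\le\eps_\nu\,\e^{-cM/m_\nu}\quad\text{for all }M\ge0 .
\]
(b) For $\alpha\ge1/2$, every $g\in\Sigma_K^\C$ satisfies the Bernstein inequality
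\begin{equation}\label{bern}
\Big(\sum_{j,k}|g_{j,k}|^\tau\Big)^{1/\tau}\lesssim K^\alpha\|g\| .
\end{equation}
\end{theorem}

We will use two elementary inequalities. Since $\alpha\tau+\tau/2=1$, H\"older's inequality gives
\begin{equation}\label{holder}
\sum_\nu(m_\nu^\alpha\eps_\nu)^\tau\le\Big(\sum_\nu m_\nu\Big)^{\alpha\tau}\Big(\sum_\nu\eps_\nu^2\Big)^{\tau/2}.
\end{equation}
Further, let $H\in H^2(\{y>0\})$, and let $S$ be analytic in $y>0$ with $|S|\le1$. Then
\begin{equation}\label{LP}
\iint_{y>0}\big(|H'|^2+|S'H|^2\big)\,y\dd A\lesssim\|H\|_{H^2}^2 .
\end{equation}
For the first term this is Plancherel's theorem, and the second follows from $S'H=(SH)'-SH'$.

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
1. \emph{Separation of the endpoints.} Fix a smooth function $\chi:[0,1]\to[0,1]$ that vanishes on $[0,\e^{-4}]$ and equals $1$ on $[\e^{-2},1]$. Put $\zeta:=\chi(|\Theta|^2)$. Then $\zeta R=\zeta F/\Theta$ is smooth in $\Pi$, and $\zeta=1$ at all points of $y\ge0$ outside $\UU$. For $t\in(0,1)$ define, in the $L^2$ sense,
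\[
(Ag)(t):=\frac1{2\pi}\int_\R\Big(\tfrac12(1-\zeta)G+\zeta R\Big)(x)\,\e^{\ii xt}\dd x ,
\]
where the integral is taken over the line $y=0$.

Let $g^\sharp(t):=\overline{g(1-t)}$. This sum has the conjugate frequencies, so we can use the same $d$, $\Theta$ and $\zeta$ for it. On $y=0$, the functions $G$ and $R$ belonging to $g^\sharp$ are $\e^{-\ii x}\overline G$ and $-\overline{R_1}$. Hence $(Ag^\sharp)^\sharp$ is the inverse Fourier transform of $\frac12(1-\zeta)G-\zeta\e^{-\ii x}R_1$. By \eqref{G},
\[
g=Ag+(Ag^\sharp)^\sharp .
\]
The map $\sharp$ is an antilinear isometry. It preserves $\e^{2\pi\ii nt}\PP_M$ for $n\in\Z$, and it maps $\psi_{j,k}$ to $\psi_{-j,k}$. It therefore suffices to prove both assertions for $Ag$, with bounds in terms of $\|g\|$.

2. \emph{An integral over $\UU$.} For $h\in L^2(0,1)$ let $\hat h(z):=\int_0^1h(t)\e^{\ii zt}\dd t$. We have $R(z)=O(1/|z|)$, and $\hat h(z)\to0$ as $|z|\to\infty$ in $y\ge0$. Stokes' theorem and an integration by parts give
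\[
\int_\R\zeta R\,\hat h\dd x=2\ii\iint_{y>0}\bar\partial\zeta\;R\,\hat h\dd A
=4\iint_{y>0}\partial\big(\bar\partial\zeta\;R\,\hat h\big)\,y\dd A
=\iint_{y>0}\big(V_0\hat h+V_1\hat h'\big)\,y\dd A .
\]
Here, with $\chi'$ and $\chi''$ evaluated at $|\Theta|^2$,
\[
V_1=4\chi'F\,\overline{\Theta'},\qquad V_0=4\,\overline{\Theta'}\,\big(\chi'F'+\chi''\,\overline\Theta\,F\Theta'\big).
\]
Both functions vanish outside $\UU$. With $\varrho:=|F'|+|F\Theta'|$ we have $|V_1|\lesssim\varrho$ and $|V_0|\lesssim\varrho|\Theta'|$.

For a Borel set $D\subset\{y\ge0\}$ we put
\begin{align*}
g_D(t)&:=\frac1{4\pi}\int_{D\cap\R}(1-\zeta)G\,\e^{\ii xt}\dd x+\frac1{2\pi}\iint_D(V_0+\ii tV_1)\,\e^{\ii zt}\,y\dd A,\\
\eps(D)^2&:=\int_{D\cap\R}|G|^2\dd x+\iint_D\varrho^2\,y\dd A .
\end{align*}
If finitely many disjoint sets $D_\nu$ cover $\UU$, then by Theorem~\ref{thm:R} and \eqref{LP},
\begin{equation}\label{split}
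Ag=\sum_\nu g_{D_\nu},\qquad\sum_\nu\eps(D_\nu)^2\lesssim\|g\|^2 .
\end{equation}
The Cauchy--Schwarz inequality shows that
\begin{equation}\label{dual}
\Big|\int_0^1g_Dh\dd t\Big|\lesssim\eps(D)\Big(\int_{D\cap\R}|\hat h|^2\dd x+\iint_D\big(|\hat h'|^2+|\Theta'\hat h|^2\big)\,y\dd A\Big)^{1/2}.
\end{equation}
In particular, $\|g_D\|\lesssim\eps(D)$ by \eqref{LP}.

3. \emph{Proof of (a).} By Lemma~\ref{lem:U}(a) and \eqref{split}, it suffices to show the following. If $D\subset D(\omega,m)\cap\{y\ge0\}$ with $\omega\in\R$, then
\begin{equation}\label{poly}
\dist\big(g_D,\e^{\ii\omega t}\PP_M\big)\lesssim\e^{-cM/m}\,\eps(D)\qquad\text{for all }M\ge0 .
\end{equation}
Let $\theta:=\e^{-3}$. Since $\|g_D\|\lesssim\eps(D)$, we may assume $\theta M\ge2m$. By duality, we have to estimate $\int g_Dh$ for $h$ with $\|h\|=1$ and $\int_0^1h(t)t^l\e^{\ii\omega t}\dd t=0$ for $l<M$. For such $h$, Taylor's formula gives
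\[
|\hat h(x)|\le\frac{|x-\omega|^M}{M!}\le\e^{-2M}\qquad\text{on }J:=[\omega-\theta M,\omega+\theta M].
\]
Let $S$ be the outer function in $y>0$ whose modulus is $\e^{-M/2}$ on $J$ and $1$ on $\R\setminus J$. Then $H:=\hat h/S^2$ satisfies $\|H\|_{H^2}\lesssim1$. Moreover, $|S(z)|=\exp(-\frac M2\Omega(z))$, where $\Omega(z)$ is the harmonic measure of $J$ at $z$.

Let $z\in D$, so that $|z-\omega|^2\le m^2(y+2)$. If $|z-\omega|\le\theta M$, then $\Omega(z)\ge\frac12$. Otherwise $y+2\ge4$, and
\[
\Omega(z)\gtrsim\frac{My}{|z-\omega|^2}\gtrsim\frac M{m^2}.
\]
In both cases $|S(z)|\le\e^{-cM/m}$. From $\hat h=S\cdot(SH)$ we obtain on $D$
\[
|\hat h|\le\e^{-cM/m}|H|,\qquad|\hat h'|\le\e^{-cM/m}\big(|S'H|+|(SH)'|\big).
\]
Inserting this into \eqref{dual} and applying \eqref{LP} proves \eqref{poly}.

4. \emph{Proof of (b).} We use \eqref{split} with the $O(K)$ boxes from Lemma~\ref{lem:U}(b). Let $D$ be a box of level $l$, and let $x_D$ be the real part of its center. On $D$ we have $|\Theta'|\le1/Y\lesssim2^{-l}$. By the Cauchy--Schwarz inequality,
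\[
\int_{D\cap\R}|G|\dd x+\iint_D\big(|V_0|+2^{-l}|V_1|\big)\,y\dd A\lesssim2^{l/2}\eps(D).
\]
Hence $g_D(t)=\e^{\ii x_Dt}u(t)$, where for each $r\ge0$
\[
|u^{(r)}(t)|\lesssim\eps(D)\,2^{l(r+1/2)}\exp(-2^{l-2}t),\qquad0\le t\le1 .
\]
On the support of $\varphi_j$ we have $t\ge2^{-j-2}$ for $j\ge1$ and $t\ge\frac14$ for $j\le0$. Integrating by parts $r$ times, we find
\[
|\langle g_D,\psi_{j,k}\rangle|\lesssim\eps(D)\,\big(2^{-|j-l|/2}+2^{-|j|/2}\big)\big(1+|2\pi k-2^{-|j|}x_D|\big)^{-r}.
\]
For $r\tau>1$ this gives $\sum_{j,k}|\langle g_D,\psi_{j,k}\rangle|^\tau\lesssim\eps(D)^\tau$. Since $\tau\le1$, we may add these estimates over the boxes. Now \eqref{holder} with $m_\nu=1$ yields \eqref{bern}.
\end{proof}

\section{Proofs of the Characterizations}\label{sec:proofs}

\subsection{Comparison of Approximation Schemes}

A \emph{scheme} in a Hilbert space is a sequence of sets $\{0\}=S_0\subset S_1\subset\dots$ that are closed under scalar multiplication and satisfy $S_m+S_n\subset S_{m+n}$. We write $E_K(f)=\dist(f,S_K)$. The sets $\Sigma_K^X$ and $\PP_K$ are schemes in $L^2(0,1)$. The errors $\sigma_K$ and $\sigma_K^\Gamma$ belong to schemes in $\ell^2$, and we use the same symbols for arbitrary sequences.

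Taking differences of almost best approximations from $S_{2^l-1}$, we can write every $f$ with $\|E(f)\|_{\alpha,\tau}<\infty$ as
\begin{equation}\label{tele}
f=\sum_{l\ge1}s_l,\qquad s_l\in S_{2^{l+1}},\qquad\sum_l(2^{l\alpha}\|s_l\|)^\tau\lesssim\|E(f)\|_{\alpha,\tau}^\tau .
\end{equation}

\begin{lemma}\label{lem:sum}
Let $f=\sum_\nu s_\nu$ with $s_\nu\in S_{m_\nu}$. Assume that $\alpha>1/2$ or that the $s_\nu$ are pairwise orthogonal. Then
\begin{equation}\label{atoms}
\|E(f)\|_{\alpha,\tau}^\tau\lesssim\sum_\nu(m_\nu^\alpha\|s_\nu\|)^\tau .
\end{equation}
Consequently, for $\alpha>1/2$ and arbitrary $f_\nu$,
\begin{equation}\label{triangle}
\Big\|E\Big(\sum_\nu f_\nu\Big)\Big\|_{\alpha,\tau}^\tau\lesssim\sum_\nu\|E(f_\nu)\|_{\alpha,\tau}^\tau .
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda_\nu:=\|s_\nu\|/\sqrt{m_\nu}$. The right-hand side of \eqref{atoms} equals $\sum m_\nu\lambda_\nu^\tau$, and we may assume it is finite. Let $\rho=2$ in the orthogonal case and $\rho=1$ otherwise, so that $\tau<\rho$. For $\lambda>0$ define
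\[
n(\lambda):=\sum_\nu m_\nu\min\{1,(\lambda_\nu/\lambda)^\rho\}.
\]
In the orthogonal case we keep the terms with $\lambda_\nu>\lambda$. Their total size is at most $n(\lambda)$, and the squared error is at most $\lambda^2n(\lambda)$. In the other case we keep $s_\nu/\theta_\nu$ independently with probability $\theta_\nu=\min\{1,\lambda_\nu/\lambda\}$. Then the same two bounds hold in expectation. By Markov's inequality, some outcome satisfies both up to a factor $3$.

Hence $E_{\lfloor x\rfloor}(f)\le\lambda(x)\sqrt x$ for $x>0$, where $\lambda(x):=\inf\{\lambda:3n(\lambda)\le x\}$. It follows that
\[
\int_0^\infty\big(x^\alpha E_{\lfloor x\rfloor}(f)\big)^\tau\frac{\mathrm dx}x\le\int_0^\infty\lambda(x)^\tau\dd x\le3\tau\int_0^\infty n(\lambda)\lambda^{\tau-1}\dd\lambda\lesssim\sum_\nu m_\nu\lambda_\nu^\tau .
\]
This is \eqref{atoms}. Applying \eqref{tele} to each $f_\nu$ gives \eqref{triangle}.
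\end{proof}

\begin{lemma}\label{lem:transfer}
Let $T$ be a bounded linear map between Hilbert spaces with schemes $S$ and $S'$, whose errors are $E$ and $E'$. Assume that
\begin{equation}\label{hyp}
\|E'(Ts)\|_{\alpha,\tau}\lesssim m^\alpha\|s\|\qquad\text{for all }m\ge1,\ s\in S_m .
\end{equation}
Then $E'(Tf)\prec_\beta E(f)$ for all $f$ and all $0<\beta<\alpha$.
\end{lemma}

\begin{proof}
By monotonicity, \eqref{hyp} implies $E'_M(Ts)\lesssim(m/M)^\alpha\|s\|$ for $M\ge1$. Let $g_l\in S_{2^l-1}$, $l=0,\dots,L$, be almost best approximations of $f$. We approximate $T(g_l-g_{l-1})$ from $S'_{M_l}$, where $M_l=\lceil2^l2^{(L-l)\beta/\alpha}\rceil$. Since $\sum_lM_l\le C2^L$ for an integer constant $C$, we obtain
\[
E'_{C2^L}(Tf)\lesssim\sum_{l=0}^L2^{-(L-l)\beta}E_{2^l-1}(f).
\]
The assertion follows by monotonicity of both sequences.
\end{proof}

\subsection{Estimates for a Single Block}

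Note that $e_M\lesssim\eps\min\{1,(m/M)^r\}$ for all $M\ge0$, with some $r>\alpha$, implies $\|e\|_{\alpha,\tau}\lesssim m^\alpha\eps$.

\begin{lemma}\label{lem:single}
Let $n\in\Z$ and $m\in\N$.

(a) If $s=\sum_{(j,k)\in\Gamma(n,m)}\gamma_{j,k}\psi_{j,k}$, then $\|\delta(\e^{-2\pi\ii nt}s)\|_{\alpha,\tau}\lesssim m^\alpha\|\gamma\|_{\ell^2}$ for all $\alpha>0$.

(b) If $p\in\PP_m$, then $\|\sigma^\Gamma(\e^{2\pi\ii nt}p)\|_{\alpha,\tau}\lesssim m^\alpha\|p\|$ for $0<\alpha<1$.

(c) For all $\alpha>0$ we have $\|E^\C(\psi_{j,k})\|_{\alpha,\tau}\lesssim1$, uniformly in $j$ and $k$.
\end{lemma}

\begin{proof}
We use the operator $\mathcal Lu:=-(t(1-t)u')'$. Its eigenfunctions are the Legendre polynomials on $(0,1)$, with the eigenvalues $l(l+1)$.

1. Write $u=\e^{-2\pi\ii nt}s=\sum_ju_j$, where $u_j$ collects the terms of level $j$. Only levels with $2^{|j|/2}\le m$ occur. On the support of $u_j$ we have $t(1-t)\asymp2^{-|j|}$. By Parseval's identity and the definition of a block,
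\[
\|u_j^{(a)}\|\lesssim(m2^{|j|/2})^a\,\|\gamma_{j,\cdot}\|_{\ell^2}.
\]
The operator $\mathcal L^r$ contains $2r$ derivatives and $r$ factors $t(1-t)$. So its coefficient of $u^{(a)}$ is a polynomial divisible by $(t(1-t))^{(a-r)_+}$. For $0\le a\le2r$ we have $(m2^{|j|/2})^a2^{-|j|(a-r)_+}\le m^{2r}$. The supports of the $u_j$ have bounded overlap, and therefore $\|\mathcal L^ru\|\lesssim m^{2r}\|\gamma\|_{\ell^2}$. This gives $\delta_M(u)\lesssim(m/M)^{2r}\|\gamma\|_{\ell^2}$ for every $r$, and (a) follows.

2. The Legendre expansion shows that $\|p\|_\infty\le m\|p\|$ and $\int_0^1t(1-t)|p'|^2\le m^2\|p\|^2$. For $M\ge2m$ we estimate the energy of the coefficients of $\e^{2\pi\ii nt}p$ outside $\Gamma(n,M)$. The levels with $2^{|j|/2}>M/2$ contribute at most
\[
\sum_{2^{|j|/2}>M/2}\|\varphi_jp\|^2\lesssim(m/M)^2\|p\|^2 .
\]
On the other levels, the indices outside the block satisfy $|2^{|j|}k-n|\ge\frac12M2^{|j|/2}$. By Parseval's identity for $(\varphi_jp)'$, they contribute at most a constant times
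\[
M^{-2}\sum_{2^{|j|}\le M^2}2^{-|j|}\|(\varphi_jp)'\|^2
\lesssim M^{-2}\Big(\int_0^1t(1-t)|p'|^2+\sum_{2^{|j|}\le M^2}2^{|j|}\int_{\operatorname{supp}\varphi_j}|p|^2\Big).
\]
In the last sum, the levels with $2^{|j|}\le m^2$ together give $O(m^2\|p\|^2)$. Each further level gives $O(\|p\|_\infty^2)$. Hence
\[
\sigma_M^\Gamma(\e^{2\pi\ii nt}p)\lesssim(m/M)\sqrt{\log(M/m)}\;\|p\|,
\]
and (b) follows.

3. The Laguerre functions are eigenfunctions of $u\mapsto-(tu')'+tu/4$ in $L^2(0,\infty)$, with the eigenvalues $l+\frac12$. Since $\varphi$ and $\varphi_0$ are smooth and compactly supported in $(0,\infty)$, their distances to $\e^{-t/2}\PP_M$ are $O(M^{-r})$ for every $r$. Dilation, modulation and the map $\sharp$ preserve the number of frequencies. This proves (c).
\end{proof}

\subsection{Conclusion of the Proofs}

Let $Tf:=(f_{j,k})$, so that $T^*\gamma=\sum\gamma_{j,k}\psi_{j,k}$ and $T^*T$ is the identity.

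\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $\alpha>1/2$ and $g\in\Sigma_K^\R$. By Theorem~\ref{thm:dec}(a) and \eqref{holder},
\begin{equation}\label{realbern}
g=\sum_\nu u_\nu\,\e^{2\pi\ii n_\nu t},\qquad\sum_\nu\|\delta(u_\nu)\|_{\alpha,\tau}^\tau\lesssim(K^\alpha\|g\|)^\tau .
\end{equation}
Since $E^\Z_M(u\,\e^{2\pi\ii nt})\le\delta_M(u)$, inequality \eqref{triangle} gives $\|E^\Z(g)\|_{\alpha,\tau}\lesssim K^\alpha\|g\|$. As $\alpha$ can be arbitrarily large, Lemma~\ref{lem:transfer} yields $E^\Z(f)\prec_\beta E^\R(f)$ for all $\beta$.

If $f=\sum_nu_n\e^{2\pi\ii nt}$, then \eqref{triangle} shows that $\|E^\R(f)\|_{\alpha,\tau}^\tau\lesssim\sum_n\|\delta(u_n)\|_{\alpha,\tau}^\tau$. Conversely, let $\|E^\R(f)\|_{\alpha,\tau}$ be finite. We expand $f$ as in \eqref{tele} and apply \eqref{realbern} to each $s_l$. The resulting series converges absolutely in $L^2$, because $\tau<1$. We collect the terms with the same carrier $n$ and apply \eqref{triangle} to the scheme $(\PP_m)$. This gives the required expansion.
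\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
1. Let $\gamma$ be supported in a union of blocks of total size at most $K$. We split $\gamma$ into disjointly supported parts, one in each block. For $\alpha>1/2$, Lemma~\ref{lem:single}(a), \eqref{triangle} and \eqref{holder} give $\|E^\R(T^*\gamma)\|_{\alpha,\tau}\lesssim K^\alpha\|\gamma\|_{\ell^2}$. Lemma~\ref{lem:transfer}, applied to $T^*$ and the sequence $Tf$, shows that $E^\R(f)\prec_\beta\sigma^\Gamma(f)$ for all $\beta$.

2. Let $1/2<\alpha<1$. Expanding $u$ into polynomials by \eqref{tele}, we deduce from Lemma~\ref{lem:single}(b) and \eqref{triangle} that
\[
\|\sigma^\Gamma(u\,\e^{2\pi\ii nt})\|_{\alpha,\tau}\lesssim\|\delta(u)\|_{\alpha,\tau}.
\]
Together with \eqref{realbern} and \eqref{triangle}, this gives $\|\sigma^\Gamma(g)\|_{\alpha,\tau}\lesssim K^\alpha\|g\|$ for $g\in\Sigma_K^\R$. By Lemma~\ref{lem:transfer}, $\sigma^\Gamma(f)\prec_\beta E^\R(f)$ for all $\beta<1$.

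3. It remains to prove \eqref{sandwich} with $\sigma^\Gamma$ in place of $E^\R$. The index $(j,k)$ lies in the block $\Gamma(2^{|j|}k,\lceil2^{|j|/2}\rceil)$. So the upper estimate is the orthogonal case of \eqref{atoms}.

For the lower estimate, let $\Gamma_l$ be an almost optimal union of blocks of total size at most $2^l-1$. Let $\gamma^l$ be the restriction of $Tf$ to $\Gamma_l\setminus(\Gamma_0\cup\dots\cup\Gamma_{l-1})$. These sequences have disjoint supports and add up to $Tf$. They satisfy $\sum_l(2^{l\alpha}\|\gamma^l\|_{\ell^2})^\tau\lesssim\|\sigma^\Gamma(f)\|_{\alpha,\tau}^\tau$. On level $j$, the sequence $\gamma^l$ has at most $3\cdot2^l2^{-|j|/2}$ nonzero entries. By H\"older's inequality,
\[
2^{|j|\alpha\tau/2}\sum_k|f_{j,k}|^\tau\lesssim\sum_l2^{l\alpha\tau}\|\gamma^l_{j,\cdot}\|_{\ell^2}^\tau .
\]
Taking the $\ell^{2/\tau}$ norm in $j$ and using Minkowski's inequality, we obtain $|f|_{\alpha,2}^\tau\lesssim\sum_l(2^{l\alpha}\|\gamma^l\|_{\ell^2})^\tau$.
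\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Let $\alpha>1/2$. By \eqref{bern} and \eqref{atoms}, we have $\|\sigma(g)\|_{\alpha,\tau}\lesssim K^\alpha\|g\|$ for $g\in\Sigma_K^\C$. If $\gamma$ has at most $K$ nonzero entries, then Lemma~\ref{lem:single}(c), \eqref{triangle} and \eqref{holder} give $\|E^\C(T^*\gamma)\|_{\alpha,\tau}\lesssim K^\alpha\|\gamma\|_{\ell^2}$. Lemma~\ref{lem:transfer}, applied to $T$ and to $T^*$, proves the two relations. The last assertion is Stechkin's equivalence $\|\sigma(\gamma)\|_{\alpha,\tau}\asymp\|\gamma\|_{\ell^\tau}$, which holds for all sequences and all $\alpha>0$, see \cite{DeV}.
\end{proof}

\section{Rates for Function Classes and Examples}\label{sec:ex}

We first consider the Besov spaces $B^s_{p,q}(0,1)$, with no boundary conditions. For their unit balls, complex frequencies do not improve on real ones.

\begin{corollary}
Let $1\le p,q\le\infty$ and $s>s_0:=(1/p-1/2)_+$. Then, for $X=\R$ and for $X=\C$,
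\[
\sup\big\{E_K^X(f):\ \|f\|_{B^s_{p,q}(0,1)}\le1\big\}\asymp K^{-(s-s_0)} .
\]
\end{corollary}

\begin{proof}
The space embeds into $B^{s-s_0}_{2,\infty}(0,1)$. The upper bound follows by extending $f$ to a $2$-periodic function of this class and truncating its Fourier series.

For the lower bound we use \eqref{bern} with $\tau=1$. It gives $|\langle f,g\rangle|\lesssim\sqrt K\,\|g\|\sup|f_{j,k}|$ for $g\in\Sigma_K^\C$, and hence
\begin{equation}\label{flat}
E_K^\C(f)^2\ge\|f\|^2-CK\sup_{j,k}|f_{j,k}|^2 .
\end{equation}
Fix a smooth function $u\ne0$ supported in $[-\frac18,\frac18]$, and let $L=C_1K$ with a large constant $C_1$. For $p\le2$ take $f(t)=\sqrt L\,u(L(t-\frac12))$. For $p>2$ take $f(t)=u(t-\frac12)\e^{\ii Lt^2}$. In both cases $\|f\|\asymp1$ and $\|f\|_{B^s_{p,q}}\lesssim L^{s-s_0}$. Moreover $\sup|f_{j,k}|\lesssim L^{-1/2}$, in the second case by van der Corput's lemma. Now \eqref{flat} gives $E_K^\C(f)\gtrsim1$.
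\end{proof}

For individual signals the two models differ. We call the supremum of all $\alpha$ with $E_K^X(f)=O(K^{-\alpha})$ the \emph{order} of $f$ for $X$.

\begin{corollary}
Let $f(t)=t^\beta\exp(\ii t^{-\gamma})$ with $\gamma>0$ and $-1/2<\beta<\gamma$. The order of $f$ is $(2\beta+1)/(2\gamma+1)$ for real frequencies and $(2\beta+1)/(2\gamma)$ for complex frequencies.
\end{corollary}

\begin{proof}
For $j\le0$ we have $\|f_{j,\cdot}\|_{\ell^\tau}\lesssim2^{-|j|/2}$. For $j\ge1$,
\[
f_{j,k}=2^{-j(\beta+1/2)}\int\varphi(x)\,x^\beta\exp\big(\ii2^{j\gamma}x^{-\gamma}-2\pi\ii kx\big)\dd x .
\]
The integrals are $O(2^{-j\gamma/2})$ by van der Corput's lemma. They are $O(|k|^{-r})$ for every $r$ when $|k|\ge C2^{j\gamma}$. By Parseval's identity, their $\ell^2$ norm is a constant independent of $j$. Hence $\|f_{j,\cdot}\|_{\ell^\tau}\asymp2^{-j(\beta+1/2-\gamma\alpha)}$. The assertions follow from \eqref{sandwich} and Theorem~\ref{thm:complex}.
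\end{proof}

The case $\beta=0$, $\gamma=1$ is the example from the introduction. Our last example includes orders larger than $1$.

\begin{corollary}
Let $f(t)=t^\beta$, where $\beta>-1/2$ is not an integer. Then $E_K^\R(f)\asymp K^{-2\beta-1}$, whereas the order of $f$ for complex frequencies is infinite.
\end{corollary}

\begin{proof}
The coefficients $f_{j,k}$ decay geometrically in $|j|$ and rapidly in $k$. So Theorem~\ref{thm:complex} gives the second assertion. The orthonormal Legendre coefficients of $f$ are
\[
\frac{\sqrt{2l+1}\,\Gamma(\beta+1)^2}{\Gamma(\beta+l+2)\,\Gamma(\beta-l+1)}=O(l^{-2\beta-3/2}),
\]
where $\Gamma$ denotes the gamma function. Thus $E_K^\R(f)\le\delta_K(f)\lesssim K^{-2\beta-1}$.

For the lower bound we use the inequality $\|g\|_\infty\lesssim K\|g\|$ for $g\in\Sigma_K^\R$. It is known \cite{Er}, and it also follows from Theorem~\ref{thm:dec}(a) and $\|p\|_\infty\le m\|p\|$ for $p\in\PP_m$. Let $g\in\Sigma_K^\R$ and $E:=\|f-g\|$. Let $\Delta$ be the forward difference of order $r>\beta+1$ with step $h\le1/(2r)$. Then $\Delta f(t)=h^\beta\Phi(t/h)$, where $\Phi\in L^2(0,\infty)$ does not vanish identically on $(0,1)$. Further, $\Delta g\in\Sigma_K^\R$ and $\|\Delta f-\Delta g\|_{L^2(0,1/2)}\le2^rE$. Applying the pointwise inequality to $\Delta g$ on $(0,\frac12)$, we get
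\[
h^{\beta+1/2}\lesssim\|\Delta g\|_{L^2(0,h)}+E\lesssim K\sqrt h\,\big(h^{\beta+1/2}+E\big)+E .
\]
The choice $h=cK^{-2}$ with a small constant $c$ gives $E\gtrsim K^{-2\beta-1}$.
\end{proof}

\end{document}
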